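\documentclass{amsart}

\usepackage{amsmath,amsfonts,amsthm,amssymb,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorema}{Theorem A}
\newtheorem*{theoremb}{Theorem B}
\newtheorem*{theoremc}{Theorem C}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{definitionnonum}{Definition}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\tef}{transcendental entire function}
\newcommand\qfor{\quad\text{for }}
\newcommand\N{\mathbb{N}}
\newcommand\Z{\mathbb{Z}}
\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\eps{\varepsilon}
\newcommand\cL{\mathcal{L}}
\newcommand\cT{\mathcal{T}}
\newcommand\cC{\mathcal{C}}
\newcommand\cH{\mathcal{H}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\PC}{\operatorname{PC}}
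\newcommand{\ldim}{\underline{\dim}_B}
\newcommand{\udim}{\overline{\dim}_B}

\makeatletter
\def\blfootnote{\xdef\@thefnmark{}\@footnotetext}
\makeatother

\begin{document}

\title[The size of Julia sets]{The size of Julia sets and the topology of Fatou components}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the size of the Julia set of a {\tef}, and how it depends on the connectivity of the Fatou components.

First, we construct a function whose Julia set is connected and has Hausdorff dimension one. Thus the multiply connected Fatou components in Bishop's example of dimension one are not necessary. Second, we show that every non-empty compact nowhere dense subset of the line occurs as the cross-section of a Julia set. This determines all possible combinations of Hausdorff, box and packing dimension. In particular, $(s,t)$ is the pair of Hausdorff and packing dimensions of a transcendental Julia set if and only if $1\leq s\leq t\leq 2$. This completes results of Stallard, of Bishop and of Burkart.
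\end{abstract}
\maketitle

\blfootnote{2020 \itshape Mathematics Subject Classification. \normalfont Primary 37F10; Secondary 30D05, 37F35, 28A78.}

\section{Introduction}
Baker \cite{Baker63} discovered that the Fatou set $F(f)$ of a {\tef} $f$ can have a multiply connected component; we refer to \cite{Ber93} for the basic theory. Such components are bounded and wandering \cite{Baker84}, and their iterates contain very large annuli \cite{Zheng}. Nicks and Sixsmith \cite{NS} showed that much of this description of their size and topology survives for quasiregular maps of $\R^d$. Here we return to entire functions and consider the complementary set. We ask which sizes are possible for the Julia set $J(f)$, and how far the answer depends on the topology of the Fatou components.

We begin with what is known. We write $\dim_H$, $\dim_P$, $\ldim$ and $\udim$ for the Hausdorff, packing, lower box and upper box dimensions. The first statement below is due to Baker \cite{Baker75}. The second combines results of McMullen \cite{McM87}, Stallard \cite{St96,St00}, and Rippon and Stallard \cite{RS05}.
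\begin{theorema}
If $f$ is a {\tef}, then $J(f)$ contains a non-degenerate continuum, and so $\dim_H J(f)\geq 1$. For functions with a bounded set of singular values, $\dim_P J(f)=2$ and the possible values of $\dim_H J(f)$ form the interval $(1,2]$.
\end{theorema}
The question whether Baker's lower bound is attained was open for about forty years, until it was answered by Bishop \cite{Bishop}.
\begin{theoremb}
There is a {\tef} $f$ with $\dim_H J(f)=\dim_P J(f)=1$.
\end{theoremb}
Burkart \cite{Burkart} then found the first packing dimensions other than $1$ and $2$.
\begin{theoremc}
If $1<s<2$ and $\eps>0$, then there is a {\tef} $f$ such that $\dim_H J(f)$ and $\dim_P J(f)$ both lie within $\eps$ of $s$.
\end{theoremc}
The functions in Theorem~B and Theorem~C have multiply connected Fatou components, as do the later examples of dimension one in \cite{BL}, and these components are central to the proofs. There are reasons to suspect that they are unavoidable. Without them, $\dim_P J(f)=2$ under a mild lower bound on the growth of $f$ \cite{Ber12}. Also, $\dim_H J(f)>1$ whenever $f$ has a logarithmic tract over infinity \cite{BKZ}.

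This leaves two questions. Does Hausdorff dimension one force a multiply connected Fatou component? And which pairs of dimensions occur? To the best of our knowledge both have remained open. Indeed, we know of no earlier example with $\dim_H J(f)<\dim_P J(f)<2$, or with $\dim_H J(f)=1<\dim_P J(f)$.

Our first result answers the first question in the negative. Here a \emph{gauge} is a continuous increasing function $g:[0,\infty)\to[0,\infty)$ with $g(0)=0$, and $\cH^g$ is the corresponding Hausdorff measure.
\begin{theorem}
\label{theo:connected}
Suppose that $g$ is a gauge with $g(r)/r\to0$ as $r\to0$. Then there is a {\tef} $f$ such that:
\begin{enumerate}[(a)]
\item every Fatou component of $f$ is bounded and simply connected;
\item $J(f)$ is connected; and
\item $\cH^g(J(f))=0$.
\end{enumerate}
In particular, there is a {\tef} whose Julia set is connected and has Hausdorff dimension one.
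\end{theorem}
\begin{remark}\normalfont
The theorem is false for $g(r)=r$, since a non-degenerate continuum has positive length. The proof uses Runge's theorem inductively, a method introduced into this subject by Eremenko and Lyubich \cite{EL}. Runge's theorem says nothing about the function away from the sets of approximation, which is where the Julia set lies. We regain control there by adding a high power of a polynomial with a suitable lemniscate. Such polynomials were used to prescribe the shapes of Julia sets by Lindsey and Younsi \cite{LY}.
\end{remark}

For the second question we prove a structure theorem. If $X$ is a bounded set, then $N(X,\eps)$ denotes the least number of sets of diameter at most $\eps$ needed to cover $X$. We write $S^1$ for the unit circle and $M(r,f)$ for the maximum modulus of $f$.
\begin{theorem}
\label{theo:section}
Suppose that $C\subset\R$ is non-empty, compact and nowhere dense. Then there is a {\tef}
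$$
f(z)=\lambda\prod_{j=1}^\infty\left(1+\frac{z}{a_j}\right),\qquad \lambda, a_j>0,
$$
with a multiply connected Fatou component, such that:
\begin{enumerate}[(a)]
\item $J(f)$ contains a bi-Lipschitz image of $C\times S^1$;
\item $J(f)$ is the union of a set of zero length and countably many Lipschitz images of subsets of $C\times S^1$; and
\item for each bounded open set $V$ that meets $J(f)$, there is $K>1$ with
$$
\frac{N(C,\eps)}{K\eps}\leq N(J(f)\cap V,\eps)\leq \frac{K}{\eps}\left(N(C,\eps)+\log\frac1\eps\right),\qfor 0<\eps<1.
$$
\end{enumerate}
Moreover, if $\phi(r)/\log r\to\infty$ as $r\to\infty$, then we can arrange that $\log M(r,f)\leq\phi(r)$ for all large $r$.
\end{theorem}
As a consequence, the obvious inequalities are the only restrictions on the dimensions.
\begin{theorem}
\label{theo:dims}
Suppose that $s_1,s_2,s_3\in\R$. There is a {\tef} $f$ such that
$$
\dim_H J(f)=s_1,\quad \ldim (J(f)\cap V)=s_2,\quad \udim(J(f)\cap V)=\dim_P J(f)=s_3,
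$$
for every bounded open set $V$ that meets $J(f)$, if and only if
$$
1\leq s_1\leq s_2\leq s_3\leq2.
$$
\end{theorem}
\begin{remark}\normalfont
Upper box dimension and packing dimension always agree here \cite{RS05}. Taking $C$ to be a point gives a short proof of Theorem~B, though not of Bishop's finer result on finite length. Products which behave like monomials on large annuli go back to Baker \cite{Baker63}. The small ``petals'' around the zeros, each containing a copy of a large part of the Julia set, are as in \cite{Bishop,Burkart}. The new step is to place the zeros so that their preimages accumulate on a prescribed family of closed curves. For rational maps, Cantor sets of circles were found by McMullen \cite{McM88}.
\end{remark}

The paper is organised as follows. Section~\ref{Sdefs} collects definitions and background results. In Section~\ref{Spower} we study the effect of adding a high power to a polynomial, and we apply this in Section~\ref{Sconnected} to prove Theorem~\ref{theo:connected}. Section~\ref{Ssection}, which is independent of the two before it, contains the proofs of Theorem~\ref{theo:section} and Theorem~\ref{theo:dims}.

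\section{Definitions and background results}
\label{Sdefs}
We write $B(a,r)$ for the open disc of centre $a$ and radius $r$, and $\ell(X)$ for the length, or one-dimensional Hausdorff measure, of $X$.

\subsection{Dimensions}
We refer to \cite{Falconer} for the definitions. Recall that $\ldim X$ and $\udim X$ are the lower and upper limits of $\log N(X,\eps)/\log(1/\eps)$ as $\eps\to0$. If $\psi$ is $r$-Lipschitz on $X$, then $N(\psi(X),\eps)\leq N(X,\eps/r)$. Part (a) of the next lemma is a case of \cite[Corollary 7.4]{Falconer}. Part (b) is \cite[Corollary 3.9]{Falconer}, applied to the closures of the sets $X\cap B(0,n)$.
\begin{lemma}
\label{lemm:falconer}
\begin{enumerate}[(a)]
\item If $C\subset\R$ is non-empty and compact, then $\dim_H(C\times S^1)=1+\dim_H C$.
\item Suppose that $X\subset\C$ is non-empty and closed, and that $\udim(X\cap V)=t$ for every bounded open set $V$ that meets $X$. Then $\dim_P X=t$.
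\end{enumerate}
\end{lemma}
Examples such as the following are well known.
\begin{lemma}
\label{lemm:sets}
If $0\leq s\leq u\leq t\leq1$, then there is a non-empty compact nowhere dense set $C\subset\R$ with $\dim_H C=s$, $\ldim C=u$ and $\udim C=t$.
\end{lemma}
\begin{proof}
Choose $A\subset\N$ such that $b(n)=\operatorname{card}(A\cap[1,n])$ satisfies $\liminf b(n)/n=u$ and $\limsup b(n)/n=t$. Let $F_n$ be the set of all sums $\sum_{m\in A,\,m\leq n}e_m2^{-m}$ with $e_m\in\{0,1\}$, and put
$$
C_1=\{0\}\cup\bigcup_{n\in\N}2^{-\sqrt n}F_n.
$$
This set is countable and compact. Since $F_n$ consists of $2^{b(n)}$ points at mutual distance at least $2^{-n}$, we have $N(C_1,2^{-n-\sqrt n-1})\geq2^{b(n)}$. Each $F_m$ is covered by $2^{b(n)}$ intervals of length $2^{-n}$, and $2^{-\sqrt m}F_m\subset[0,2^{-n}]$ for $m\geq n^2$. So $N(C_1,2^{-n})\leq n^22^{b(n)}$. Hence $\log_2N(C_1,2^{-n})=b(n)+o(n)$.

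Let $C_2$ be a point if $s=0$, a self-similar Cantor set of dimension $s$ if $0<s<1$, and a Cantor set of positive length if $s=1$. Then $\log_2N(C_2,2^{-n})=sn+o(n)$, and $C=C_1\cup C_2$ is as required.
\end{proof}

\subsection{Julia sets and Fatou components}
We use the following standard facts \cite{Ber93}, for a {\tef} or a polynomial of degree at least two. The Julia set is non-empty and completely invariant, and periodic points are dense in it. It lies in every closed set $X$ that has at least three points and satisfies $f^{-1}(X)\subset X$. A {\tef} of order zero takes every value infinitely often. For such a function, if $V$ is an open set that meets $J(f)$, then any given compact set lies in $f^n(V)$ for all large $n$.

\begin{lemma}
\label{lemm:simply}
Suppose that $f$ is a {\tef}, that $L>1$, and that for all large $r$ there is a point $z$ with $r<|z|<Lr$ and $|f(z)|\leq1$. Then every Fatou component of $f$ is simply connected.
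\end{lemma}
\begin{proof}
Suppose that $U$ is a multiply connected Fatou component, and let $U_k$ be the component containing $f^k(U)$. Baker \cite{Baker84} showed that $\dist(0,U_k)\to\infty$. Zheng \cite{Zheng} showed that, for large $k$, the set $U_k$ contains an annulus $\{r_k<|z|<R_k\}$, where $r_k\to\infty$ and $R_k/r_k\to\infty$. (These are Theorems A and C of \cite{NS}.) So $U_{k+1}$ meets the closed unit disc for all large $k$, which is a contradiction.
\end{proof}
The next lemma combines two results of Rippon and Stallard \cite[Theorems 8.1 and 1.5]{RS12}. Here $M^n$ is the $n$th iterate of $r\mapsto M(r,f)$.
\begin{lemma}
\label{lemm:web}
Suppose that $f$ is a {\tef} with no multiply connected Fatou component, and that $M(r,f)>r$ for $r\geq R>0$. Suppose that there are bounded Jordan domains $G_n\supset B(0,M^n(R))$, for $n\geq0$, such that $G_{n+1}$ lies in a bounded component of $\C\setminus f(\partial G_n)$. Then every Fatou component of $f$ is bounded, and $J(f)$ is connected.
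\end{lemma}

\subsection{Lemniscates}
If $P$ is a non-constant polynomial and $T>0$, then a line meets $\{|P|=T\}$ in at most $2\deg P$ points. So, by Crofton's formula,
\begin{equation}
\label{crofton}
\ell(\{|P|=T\}\cap B(0,r))\leq2\pi r\deg P.
\end{equation}
If all critical values of $P$ have modulus less than $T$, then $\{|P|<T\}$ is a Jordan domain with analytic boundary. We need Hilbert's lemniscate theorem with control of the length.
\begin{lemma}
\label{lemm:hilbert}
Suppose that $K_0$ and $K_1$ are disjoint closed Jordan domains with analytic boundaries. Then there is a polynomial $h$ such that $\{|h|\leq1\}$ is the union of disjoint closed Jordan domains $E_0$ and $E_1$ with the following properties, for $i=0,1$. We have $K_i\subset\inte E_i$, the curve $\Gamma_i=\partial E_i$ lies in any prescribed neighbourhood of $\partial K_i$, the derivative $h'$ has no zero on $\Gamma_i$, and $\ell(\Gamma_i)\leq2\ell(\partial K_i)$.
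\end{lemma}
\begin{proof}
Let $G$ be the Green function of the complement of $K=K_0\cup K_1$, with pole at infinity. It extends harmonically across $\partial K$, with non-zero gradient. So, for small $t>0$, the set $\{G=t\}$ consists of two Jordan curves that are $C^1$-close to $\partial K_0$ and $\partial K_1$, and $\nabla G\neq0$ on $\{t/2\leq G\leq2t\}$. Fix such a $t$.

Let $p_d$ be a Fekete polynomial of degree $d$ for $K$, normalised so that $\max_K|p_d|=1$. Its zeros lie in $K$, and $d^{-1}\log|p_d|\to G$ locally uniformly in $\C\setminus K$ \cite[Theorem 5.5.7]{Ransford}. The derivatives of these harmonic functions also converge. Put $h=e^{-dt}p_d$, with $d$ large. Within $\{t/2\leq G\leq2t\}$, the set $\{|h|=1\}$ then consists of two Jordan curves that are $C^1$-close to $\{G=t\}$, on which $h'\neq0$. The maximum and minimum principles give $|h|<1$ inside these curves and $|h|>1$ outside them.
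\end{proof}

\section{Perturbing a polynomial by a high power}
\label{Spower}
Suppose that $P$ is a polynomial of degree at least two. Let $\PC(P)$ be the union of the forward orbits of its critical values. We use the transfer operator and the Poincar\'e series at exponent one,
$$
\cL_P\rho(w)=\sum_{P(z)=w}\frac{\rho(z)}{|P'(z)|}\quad\text{and}\quad \sigma_P(w)=\sum_{m=0}^\infty\cL_P^m1(w),\qfor w\notin\PC(P).
$$
\begin{definitionnonum}\normalfont
\begin{itemize}
\item We say that $P$ is \emph{thin} if $J(P)$ has zero length and contains no critical point, all points outside $J(P)$ tend to infinity under iteration, and the series $\sigma_P$ converges locally uniformly in $\C\setminus\PC(P)$.
\item We say that $(P,R,R')$ is \emph{admissible} if $P$ is thin, $R\geq1$, $R'\geq100R$, all critical values of $P$ lie in $B(0,R')$, and the Jordan domain $D=\{|P|<R'\}$ satisfies
$$
\overline{B(0,2R)}\subset D,\qquad\overline D\subset B(0,5R),\qquad\partial D\cap\PC(P)=\emptyset,
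$$
and
\begin{equation}
\label{admissible}
\ell(\partial D)\,\max_{\partial D}\sigma_P\leq R'/64.
\end{equation}
\end{itemize}
\end{definitionnonum}
If $P$ is thin, then $\PC(P)$ has finitely many points in each disc. Away from these points, $\sigma_P$ is continuous, $\sigma_P\geq1$ and $\cL_P\sigma_P=\sigma_P-1$.

The main result of this section is the inductive step in the proof of Theorem~\ref{theo:connected}.
\begin{proposition}
\label{prop:step}
Suppose that $(P,R,R')$ is admissible, that $D=\{|P|<R'\}$, and that $\eps>0$. Suppose that $\Delta$ is a Jordan domain with analytic boundary such that $\overline\Delta\subset B(0,R')\setminus\overline D$ and $\partial\Delta\cap\PC(P)=\emptyset$, and that $\Delta$ meets both $\{|z|<6R\}$ and $\{|z|>R'/2\}$. Then there are an admissible triple $(Q,R',R'')$ and a number $c\in[8R',R''-1)$ such that:
\begin{enumerate}[(i)]
\item $|Q-P|\leq\eps$ on $\overline D$, and $|Q+c|\leq\eps$ on $\overline\Delta$;
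\item $|Q|\geq7R'$ on some Jordan curve $\gamma\subset B(0,6R)$ that surrounds $\overline D$; and
\item for each $r\in[6R,R'/2]$, the polynomial $Q$ has a zero in $\{r-1\leq|z|\leq r+1\}$.
\end{enumerate}
\end{proposition}
The proof needs two lemmas. The first is a criterion for a polynomial to be thin.
\begin{lemma}
\label{lemm:thin}
Suppose that $P$ is a polynomial of degree at least two, and that $X$ is a non-empty compact set that contains no critical value of $P$ and satisfies $P^{-1}(X)\subset\inte X$. Suppose that there is a function $\rho:X\to[1,A]$ with $\cL_P\rho\leq\rho-\frac12$ on $X$. Then $P$ is thin, $X\cap\PC(P)=\emptyset$, and $\sigma_P\leq2\rho$ on $X$.
\end{lemma}
\begin{proof}
The complement of $X$ is forward invariant, so it contains $\PC(P)$. Also $J(P)\subset P^{-1}(X)\subset\inte X$, so $J(P)$ contains no critical point. Write $\cL=\cL_P$ and $\theta=1-1/(2A)$. On $X$ we have $\cL\rho\leq\theta\rho$, and so $\cL^m1\leq A\theta^m$. We also have $\frac12\cL^m1\leq\cL^m\rho-\cL^{m+1}\rho$, and summing over $m$ gives $\sigma_P\leq2\rho$.

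Cover $J(P)$ by finitely many discs whose doubles lie in $X$. All branches of $P^{-m}$ are univalent on the doubled discs, and the images of the original discs under these branches cover $J(P)$. By Koebe's distortion theorem, the diameters of these images have sum $O(\theta^m)$. So $J(P)$ has zero length. In particular it does not separate the plane, and so its complement is the basin of infinity.

It follows that the iterates tend to infinity uniformly outside $X$. So, if $K$ is a compact set that misses $\PC(P)$, then $P^{-m_0}(K)\subset X$ for some $m_0$. Hence $\cL^{m_0+m}1\leq A\theta^m\cL^{m_0}1$ on $K$, and the series converges uniformly there.
\end{proof}
The second lemma describes the new preimages created by a high power. The point is that the bound (\ref{collar}) does not depend on the power.
\begin{lemma}
\label{lemm:collar}
Suppose that $h$ is a polynomial, that $0<\tau<1$, and that $U$ is a component of $\{1-\tau\leq|h|\leq1+\tau\}$ on which $h'\neq0$. Put $\Gamma=U\cap\{|h|=1\}$. Suppose that holomorphic functions $q_m$ converge to $q$ uniformly in a neighbourhood of $U$, that $n_m\to\infty$, and that $X$ is a compact set disjoint from $q(U)$. Put $Q_m=q_m+h^{n_m}$. Then the following holds for all large $m$ and all $w\in X$. The solutions of $Q_m(z)=w$ in $U$ are simple, each point of $\Gamma$ is within distance $1$ of such a solution, and
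\begin{equation}
\label{collar}
\sum_{z\in U,\ Q_m(z)=w}\frac1{|Q_m'(z)|}\leq\frac{\ell(\Gamma)}{\dist(w,q(U))}.
\end{equation}
\end{lemma}
\begin{proof}
All estimates below are uniform in $w\in X$ as $m\to\infty$. Write $n=n_m$ and $\varphi=h^n/(w-q_m)$. Then
$$
Q_m-w=(w-q_m)(\varphi-1),
$$
so the solutions are the points where $\varphi=1$, and at these points $|Q_m'|=|w-q_m||\varphi'|$.

The functions $n^{-1}\log|\varphi|$ converge to $\log|h|$ on $U$, together with their derivatives. So $\Gamma'=U\cap\{|\varphi|=1\}$ is a Jordan curve which tends to the Jordan curve $\Gamma$ in the $C^1$ sense, and $|\varphi'|=n|h'|(1+o(1))$ on $\Gamma'$. In particular, $\varphi$ is a covering of $S^1$ by $\Gamma'$. The solutions therefore cut $\Gamma'$ into arcs, each of which is mapped once around $S^1$ and so has length $O(1/n)$. The arc that starts at the solution $z$ has length $2\pi(1+o(1))/|\varphi'(z)|$. Hence the sum of $1/|\varphi'(z)|$ over all solutions tends to $\ell(\Gamma)/(2\pi)$, and the lemma follows.
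\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:step}]
Write $\sigma=\sigma_P$, $s=\max_{\partial D}\sigma$ and $\ell_0=\ell(\partial D)$. We choose, in this order, a set $X$ with a weight $\rho$, a polynomial $h$, the number $c$, and finally $Q$.

Take $\eta\in(0,R'/2)$ with $\overline\Delta\subset B(0,R'-\eta)$. Only finitely many points of $\PC(P)$ lie in $B(0,R')$, and none is periodic. Working backwards along their orbits, we can surround them by arbitrarily small discs so that the union $W$ of these discs and $\{|w|>R'-\eta\}$ satisfies $P(\overline W)\subset W$. The set $X_0=\C\setminus W$ is compact and misses $\PC(P)$. If the discs are small enough, then
$$
P^{-1}(X_0)\subset D\cap\inte X_0\quad\text{and}\quad\partial D\cup\partial\Delta\subset\inte X_0.
$$
Put
$$
X=X_0\cup\{2R'\leq|w|\leq6R'\}\quad\text{and}\quad A=\max_{X_0}\sigma+\frac{4s\ell_0}{\eta}+1.
$$
Define $\rho:X\to[1,A]$ by $\rho(w)=\sigma(w)$ if $|w|\leq6R$, and $\rho(w)=A$ otherwise.

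Apply Lemma~\ref{lemm:hilbert} with $K_0=\overline D$ and $K_1=\overline\Delta$. For small $\tau>0$ we have $|h|<1-\tau$ on $\overline D\cup\overline\Delta$, and the set $\{1-\tau\leq|h|\leq1+\tau\}$ has two components, $U_0\supset\Gamma_0$ and $U_1\supset\Gamma_1$, on which $h'\neq0$. By taking $\Gamma_i$ close enough to $\partial K_i$, and then $\tau$ small enough, we ensure that $U_0\cup U_1\subset\inte X_0$, that $U_0\subset B(0,6R)$, and that
\begin{equation}
\label{onU0}
\sigma\leq2s\quad\text{and}\quad R'\leq|P|\leq3R'/2\quad\text{on }U_0.
\end{equation}
Now choose $c\geq8R'$ so large that
\begin{equation}
\label{choosec}
\frac{A\,\ell(\Gamma_1)}{c-6R'}\leq\frac18.
\end{equation}

Let $q=P$ near $E_0\cup U_0$, and $q=-c$ near $E_1\cup U_1$. By Runge's theorem, there are polynomials $q_m$ that converge to $q$ uniformly in a neighbourhood of these two closed Jordan domains. Choose $n_m\geq m$ so large that $|q_m|\leq\frac12|h|^{n_m}$ on $\{|h|\geq1+\tau\}$, and put $Q_m=q_m+h^{n_m}$. Then $\deg Q_m=n_m\deg h$, we have $Q_m\to q$ locally uniformly in $\{|h|<1\}$, and
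\begin{equation}
\label{outside}
\tfrac12|h|^{n_m}\leq|Q_m|\leq2|h|^{n_m}\quad\text{on }\{|h|\geq1+\tau\}.
\end{equation}
We show that $Q=Q_m$ has the required properties when $m$ is large. \\

Part (i) is immediate, and (ii) holds with $\gamma$ the outer boundary of $U_0$. The curve $\Gamma_1$ surrounds $\Delta$ but not the origin, so it meets the circle $\{|z|=r\}$ for each $r\in[6R,R'/2]$. Thus (iii) follows from Lemma~\ref{lemm:collar}, applied to $U_1$ with $w=0$. \\

Next we verify the hypotheses of Lemma~\ref{lemm:thin} for $Q$, $X$ and $\rho$. Suppose that $w\in X$. By (\ref{outside}), every solution of $Q(z)=w$ lies in $\{|h|<1-\tau\}$, in $U_0$ or in $U_1$. The following statements hold for large $m$, uniformly in $w$.

First consider the solutions in $\{|h|<1-\tau\}$. There are none in $E_1$, where $Q$ is close to $-c$. By (\ref{onU0}) and the maximum principle, $|P|\leq3R'/2$ on $E_0$. So $E_0\cap P^{-1}(X)=P^{-1}(X_0)$. This is a compact subset of $D\cap\inte X_0$ on which $P'\neq0$, and near which $\rho=\sigma$ is continuous. By Rouch\'e's theorem, there are no such solutions if $w\notin X_0$. If $w\in X_0$, then these solutions are simple, lie in $\inte X_0$, and contribute at most $\cL_P\sigma(w)+\frac18=\sigma(w)-\frac78$ to $\cL_Q\rho(w)$.

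Next consider the solutions in $U_0$. By (\ref{onU0}), we have $\dist(w,P(U_0))\geq\eta$, and this distance is at least $R'/2$ if $|w|\leq6R$. By Lemma~\ref{lemm:collar}, these solutions are simple and contribute at most $4s\ell_0/\eta$. If $|w|\leq6R$, then they contribute at most $8s\ell_0/R'$, which is at most $\frac18$ by (\ref{admissible}).

Finally, the solutions in $U_1$ are simple and contribute at most $\frac18$, by Lemma~\ref{lemm:collar} and (\ref{choosec}).

Thus $X$ contains no critical value of $Q$, and $Q^{-1}(X)\subset\inte X$. Adding the contributions, we obtain $\cL_Q\rho(w)\leq\sigma(w)-\frac58$ if $|w|\leq6R$, and $\cL_Q\rho(w)\leq A-\frac78$ otherwise. By Lemma~\ref{lemm:thin}, the polynomial $Q$ is thin, $X\cap\PC(Q)=\emptyset$, and $\sigma_Q\leq2A$ on $X$. Note that $A$ does not depend on $m$. \\

It remains to choose $R''$. Let $h$ have degree $d$ and leading coefficient $a$. Since $\{|h|\leq1+\tau\}\subset B(0,R')$, we have
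$$
1+\tau<|h(z)|\leq|a|(3R')^d\ \text{ if }|z|=2R',\qquad|h(z)|\geq|a|(4R')^d\ \text{ if }|z|\geq5R'.
$$
Fix $T$ with $|a|(3R')^d<T<|a|(4R')^d$, so that $T>1$. Put $R''=T^{n_m}$ and $D'=\{|Q|<R''\}$. For large $m$, (\ref{outside}) gives $\overline{B(0,2R')}\subset D'$ and $\overline{D'}\subset B(0,5R')$. The zeros of $Q$ lie in $B(0,R')$, and hence so do its critical points, by the Gauss--Lucas theorem. So the critical values of $Q$ lie in $B(0,R'')$. Since $\partial D'\subset X$, we obtain from (\ref{crofton}) that
$$
\ell(\partial D')\max_{\partial D'}\sigma_Q\leq20\pi AR'd\,n_m.
$$
For large $m$ this is less than $T^{n_m}/64$, and also $R''>\max\{100R',c+1\}$. This completes the proof.
\end{proof}

\section{Proof of Theorem~\ref{theo:connected}}
\label{Sconnected}
\begin{proof}[Proof of Theorem~\ref{theo:connected}]
We construct admissible triples $(P_k,R_k,R_{k+1})$ inductively, and we write $D_k=\{|P_k|<R_{k+1}\}$. To begin, put
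$$
P_1(z)=1000(z^2-1),\qquad R_1=1,\qquad R_2=10^4.
$$
Lemma~\ref{lemm:thin} applies with $X=\overline{B(0,6)}$ and $\rho=1$, so $P_1$ is thin and $\sigma_{P_1}\leq2$ on $X$. We have $\partial D_1\subset\{3\leq|z|<4\}$, and $\ell(\partial D_1)\leq16\pi$ by (\ref{crofton}). So this triple is admissible. Put $c_0=8$ and $\eps_0=\frac12$.

Suppose that we have an admissible triple $(P_k,R_k,R_{k+1})$, together with numbers $c_{k-1}\in[8R_k,R_{k+1}-1)$ and $\eps_{k-1}>0$. Let $I_k$ be the real segment from $\max(\overline{D_k}\cap\R)$ to $R_{k+1}$. Then
$$
\Omega_k=B(0,R_{k+1})\setminus(\overline{D_k}\cup I_k)
$$
is a simply connected domain that contains $\overline{B(-c_{k-1},1)}$. The set
$$
Z_k=J(P_k)\cup\bigcup_{l\geq0}P_k^{-l}(\partial D_k\cup I_k)
$$
is a countable union of sets of finite length, and so $\cH^g(Z_k)=0$. Cover $Z_k$ by open discs $B_i$ of diameter less than $1/k$, with $\sum_ig(\diam B_i)<1/k$. Let $O_k$ be their union.

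Each point of the compact set $K_k=\overline{B(0,R_k)}\setminus O_k$ lies in $D_k$ and tends to infinity under $P_k$. Its orbit avoids $\partial D_k\cup I_k$, so the first point of this orbit outside $D_k$ lies in $\Omega_k$. Hence $K_k$ is covered by finitely many closed discs $B$, for each of which there is $n\geq1$ with $P_k^l(B)\subset D_k$ for $0\leq l<n$, and $P_k^n(B)\subset\Omega_k$.

Let $\Delta_k$ be the image of $B(0,r)$ under a Riemann map from the unit disc onto $\Omega_k$. For a suitable $r$ close to $1$, the domain $\Delta_k$ contains all these sets $P_k^n(B)$, contains $B(-c_{k-1},1)$, and satisfies the hypotheses of Proposition~\ref{prop:step}. By continuity, we can choose $\eps_k\in(0,\eps_{k-1}/2]$ with the following property.
\begin{equation}
\label{stable}
\parbox{0.8\textwidth}{If $f$ is entire and $|f-P_k|\leq2\eps_k$ on $\overline{D_k}$, then the orbit under $f$ of each point of $K_k$ meets $\Delta_k$.}
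\end{equation}
Now apply Proposition~\ref{prop:step} with $\Delta=\Delta_k$ and $\eps=\eps_k$. We obtain an admissible triple $(P_{k+1},R_{k+1},R_{k+2})$, a number $c_k$ and a curve $\gamma_k$. This completes the induction. \\

The domains $D_k$ increase and exhaust the plane. So $P_k$ converges to an entire function $f$, and
\begin{equation}
\label{limit}
|f-P_k|\leq2\eps_k\leq\tfrac12\quad\text{on }\overline{D_k}.
\end{equation}
By Proposition~\ref{prop:step}(ii), we have $|f|>6R_{k+1}$ on $\gamma_k$. By Proposition~\ref{prop:step}(iii), for each $r\in[6R_k,R_{k+1}/2]$ there is a point of $\{r-1\leq|z|\leq r+1\}$ at which $|f|\leq1$. Thus $f$ is transcendental. The gaps between these intervals have ratio $12$, so Lemma~\ref{lemm:simply} applies with $L=13$. Hence every Fatou component of $f$ is simply connected.

Let $G_k$ be the domain bounded by $\gamma_k$, so that $B(0,2R_k)\subset G_k\subset B(0,6R_k)$. By (\ref{limit}), we have $M(2R_k,f)\leq2R_{k+1}$. The disc $B(0,6R_{k+1})$ contains $f(0)$ and misses $f(\partial G_k)$, so it lies in a bounded component of $\C\setminus f(\partial G_k)$. Thus Lemma~\ref{lemm:web} applies to $(G_{k_0+n})_{n\geq0}$, with $R=2R_{k_0}$ and $k_0$ large. This proves (a) and (b).

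By Proposition~\ref{prop:step}(i) and (\ref{limit}),
$$
f(\Delta_k)\subset B(-c_k,1)\subset\Delta_{k+1}.
$$
So the iterates of $f$ tend to infinity uniformly on $\Delta_k$, and $\Delta_k\subset F(f)$. It follows from (\ref{stable}) that $J(f)\cap\overline{B(0,R_k)}\subset O_k$ for every $k$. Letting $k\to\infty$, we find that every bounded subset of $J(f)$ has zero $\cH^g$ measure. This proves (c).

For the last statement take $g(r)=r/\log(e+1/r)$. Then $\dim_HJ(f)\leq1$, and equality holds by Theorem~A.
\end{proof}

\section{Proofs of Theorem~\ref{theo:section} and Theorem~\ref{theo:dims}}
\label{Ssection}
\begin{proof}[Proof of Theorem~\ref{theo:section}]
After an affine change of variable, we can assume that $C$ lies in the interior of $I=[200,201]$. We identify a point $z\neq0$ with the point $\zeta=\log z$ of the cylinder $\C/2\pi i\Z$. Unless we say otherwise, distances are measured in this cylinder. On compact subsets of $\C\setminus\{0\}$ they are comparable to Euclidean distances. The proof has five steps. \\

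\emph{Step 1: the choice of $f$.} Since $C$ is nowhere dense, there are distinct points $u_j\in I\setminus C$, for $j\geq3$, such that $\dist(u_j,C)\leq2^{-j}$ and the set of limit points of $(u_j)$ is $C$. Put
$$
C^*=C\cup\{u_j:j\geq3\}\quad\text{and}\quad\delta_j=\dist(u_j,C^*\setminus\{u_j\})\in(0,1].
$$
Let $k_1=k_2=0$ and $d_1=d_2=100$. For $j\geq3$ we choose an integer $k_j>k_{j-1}$, and put $d_j=2^{k_j}\delta_j$. For all $j\geq1$, write
$$
t_j=\frac{d_j}{2j},\qquad\rho_j=e^{-d_j/3},\qquad W_j=(j+1)^{k_j+2}.
$$
We take the $k_j$ so large that
\begin{equation}
\label{klarge}
t_j\geq j+20\quad\text{and}\quad(k_j+1)W_j\rho_j\leq2^{-j-2},\qfor j\geq1.
\end{equation}
These inequalities hold automatically for $j=1,2$, and they imply that $d_j\geq100$.

Define $\alpha_1=0$, $\alpha_2=100$ and
$$
\Phi(x)=400+\sum_{j\geq1}\max\{x-\alpha_j,0\},\quad\text{where }\alpha_j=\Phi^{k_j}(u_j)\text{ for }j\geq3.
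$$
This is a valid recursion. Indeed, the $\alpha_j$ increase, and the earlier points of the orbit of $u_j$ lie below $\alpha_j$, where only the first $j-1$ terms of the sum matter. We set
$$
a_j=e^{\alpha_j}\quad\text{and}\quad f(z)=e^{400}\prod_{j\geq1}\left(1+\frac z{a_j}\right).
$$

The slope of $\Phi$ is $j$ on $(\alpha_j,\alpha_{j+1})$, and $\Phi(x)\geq x+400$. We have $\Phi(\alpha_1)=400$, $\Phi(\alpha_2)=500$ and $\Phi(I)=[700,702]$. So the intervals $\Phi^k(I)$ move to the right, and the gap between $\Phi^k(I)$ and $\Phi^{k+1}(I)$ has length at least $499\cdot2^k$. In particular $\alpha_j\geq2^{k_j}$ for $j\geq3$, so $f$ is entire and of order zero. For $\alpha_j\leq x\leq\alpha_{j+1}$ we have
$$
\log M(e^x,f)\leq\Phi(x)+1\leq jx+401.
$$
The last statement of the theorem therefore holds if each $k_j$ is large enough.

Consider the closed set
$$
S=\{\alpha_1,\alpha_2\}\cup\bigcup_{k\geq0}\Phi^k(C)\cup\{\Phi^k(u_j):j\geq3,\ 0\leq k\leq k_j\},
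$$
and put $S'=S\setminus\{\alpha_j:j\geq1\}$. Then $\Phi^{-1}(S)=S'$. Since $\Phi$ has slope at least $2$ to the right of $\alpha_2$, the choice of $d_j$ gives
\begin{equation}
\label{separated}
\dist(\alpha_j,S\setminus\{\alpha_j\})\geq d_j\quad\text{and}\quad\dist(\Phi(\alpha_j),S)\geq d_j,\qfor j\geq1.
\end{equation}
Let $Z_1=[-\infty,t_1]$, and $Z_j=[\alpha_j-t_j,\alpha_j+t_j]$ for $j\geq2$. These intervals are disjoint and have distance at least $50$ from $S'$. Also
\begin{equation}
\label{zone}
|\Phi(x)-\Phi(\alpha_j)|\leq d_j/2,\qfor x\in Z_j.
\end{equation}
If $x=\log|z|\notin Z_i$, then the $i$th factor of $f$ is equal to $1$ or $z/a_i$, multiplied by a term $1+\xi$ with $|\xi|=e^{-|x-\alpha_i|}$. The logarithm of the product of these terms, and its derivative with respect to $\zeta$, are bounded in modulus by
\begin{equation}
\label{eta}
\eta(x)=2\sum_{i:\,x\notin Z_i}e^{-|x-\alpha_i|}<10^{-3}.
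\end{equation}

\emph{Step 2: the petals.} Let $Y=\{z:\dist(\log|z|,S)\leq1\}$. Let the \emph{petal} $\Pi_j$ be the disc in the cylinder with centre $-a_j$ and radius $\rho_j$. Write $\mu_j=e^{\Phi(\alpha_j)}$ and $\Delta_j=\{w\in\C:|w|\leq\mu_je^{1-d_j}\}$. Suppose that $f(z)\in Y$, and put $x=\log|z|$.

If $x\in Z_j$, then
$$
\left|\log|f(z)|-\Phi(x)-\log\frac{|1+z/a_j|}{\max\{1,|z|/a_j\}}\right|\leq\eta(x).
$$
By (\ref{zone}), this gives $\log|f(z)|\leq\Phi(\alpha_j)+d_j/2+1$. So (\ref{separated}) forces $f(z)\in\Delta_j$. Using (\ref{zone}) again, we see that the fraction above is at most $e^{2-d_j/2}$. Hence $z\in\Pi_j$.

If $x$ lies in no $Z_j$, then $|\log|f(z)|-\Phi(x)|\leq\eta(x)$. Since $\Phi\geq400$, the number $\Phi(x)$ is within $1.1$ of a point of $S\cap[700,\infty)$. Hence $\dist(x,S')\leq0.6$.

In both cases $z\in Y$. Thus $f^{-1}(Y)\subset Y$, and so $J(f)\subset Y$. The two cases above therefore apply to every $z\in J(f)$.

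For $z=-a_je^u\in\Pi_j$, we can write
$$
f(z)=\pm\mu_je^{(j-1)u}(1-e^u)e^{E_j(u)},\quad\text{where }|E_j|,|E_j'|<10^{-3}.
$$
Since $j\rho_j<10^{-3}$, the derivative with respect to $u$ differs from $\mp\mu_j$ by less than $\mu_j/2$. So $f$ is univalent on $\Pi_j$, it expands distances by a factor of at least $\mu_j/2$ when the image has the Euclidean metric, and $f(\Pi_j)\supset\Delta_j$. Let $\chi_j:\Delta_j\setminus\{0\}\to\Pi_j$ be the inverse map. With the cylinder metric on both sides, its Lipschitz constant is at most $2e^{1-d_j}\leq\rho_j$. Putting $J_j=J(f)\cap\Delta_j$, we have
\begin{equation}
\label{petal}
J(f)\cap\Pi_j=\chi_j(J_j).
\end{equation}
The discs $\Delta_j$ exhaust the plane, since $\Phi(\alpha_j)-d_j\geq\alpha_j$ by (\ref{separated}). \\

\emph{Step 3: comparison with a model.} In this step we lift to the $\zeta$-plane; all the constructions commute with translation by $2\pi i$. If $\re\zeta$ lies in no $Z_j$, let $p(\zeta)$ be the number of $\alpha_i$ less than $\re\zeta$, and put
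$$
A(\zeta)=400+\sum_{i\leq p(\zeta)}(\zeta-\alpha_i).
$$
Then $\re A(\zeta)=\Phi(\re\zeta)$ and $f(e^\zeta)=e^{F(\zeta)}$, where $F=A+E$ and $|E|,|E'|\leq\eta(\re\zeta)$.

Suppose that $\re\omega\in S'$. On $B(\omega,2)$, the function $p$ is constant and at least $2$. Let $\eta_\omega$ be the supremum of $\eta(\re\zeta)$ on this disc. Then $F$ is univalent on $B(\omega,2)$, and has an inverse branch
$$
G_\omega:B(A(\omega),2)\to B(\omega,2),\quad\text{with }|G_\omega'|\leq(1+\eta_\omega)/p(\omega).
$$

Let $\cT$ be the set of $\omega$ for which there are $n\geq0$ and $j=j(\omega)\geq1$ such that the points $\omega_l=A^l(\omega)$ satisfy
$$
\re\omega_l\in S'\ \text{ for }0\leq l<n,\quad\text{and}\quad e^{\omega_n}=-a_j.
$$
The real parts of $\omega_0,\ldots,\omega_{n-1}$ are at mutual distance more than $1$, and at distance at least $d_i$ from $\alpha_i$. Hence
\begin{equation}
\label{sumeta}
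\sum_{l<n}\eta_{\omega_l}\leq8e^2\sum_{i\geq1}e^{-d_i}<10^{-3}.
\end{equation}
Put $D_l=p(\omega_0)\cdots p(\omega_{l-1})$ and $D(\omega)=D_n$. Define
$$
G^\omega=G_{\omega_0}\circ\cdots\circ G_{\omega_{n-1}}\quad\text{and}\quad H(\omega)=G^\omega(\omega_n),
$$
where $D(\omega)=1$ and $G^\omega$ is the identity if $n=0$. By (\ref{sumeta}), we have $|(G^\omega)'|\leq2/D(\omega)$ on $B(\omega_n,2)$.

Let $v(\omega)=H(\omega)-\omega$. Then $v(\omega_n)=0$, and the relation $F(H(\omega_l))=H(\omega_{l+1})$ gives
\begin{equation}
\label{vrec}
p(\omega_l)v(\omega_l)+E(H(\omega_l))=v(\omega_{l+1}),\qfor l<n.
\end{equation}
So $|v|<10^{-3}$, by (\ref{sumeta}). We claim that
\begin{equation}
\label{vlip}
|v(\omega)-v(\omega')|\leq\tfrac1{100}|\omega-\omega'|,\qfor\omega,\omega'\in\cT.
\end{equation}

Suppose that $\omega\neq\omega'$. As long as $|\omega_l-\omega_l'|<1$, neither orbit has ended. For if one had, then by (\ref{separated}) both points would lie in $\alpha_j+i\pi+2\pi i\Z$, and so would be equal. This is impossible, since their difference is $D_l(\omega-\omega')$. So there is a least $m$ with $|\omega_m-\omega_m'|\geq1$, and $\omega_l-\omega_l'=D_l(\omega-\omega')$ for $l\leq m$. Put
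$$
e_l=\frac{|v(\omega_l)-v(\omega_l')|}{|\omega_l-\omega_l'|},\qfor0\leq l\leq m.
$$
Then $e_m\leq0.002$. Subtracting the two instances of (\ref{vrec}), we obtain
$$
e_l\leq e_{l+1}+\tfrac12\eta_{\omega_l}(1+e_l),\quad\text{and so}\quad1+e_l\leq(1+\eta_{\omega_l})(1+e_{l+1}),
$$
for $l<m$. Now (\ref{sumeta}) gives $e_0\leq0.01$, which proves (\ref{vlip}).

We now return to the cylinder. If $j\leq2$, then there is exactly one $\omega\in\cT$ with $j(\omega)=j$. If $j\geq3$, then the points $\omega\in\cT$ with $j(\omega)=j$ lie on the circles $\re\omega=\Phi^k(u_j)$, for $0\leq k\leq k_j$. The $k$th circle carries exactly $D(\omega)\geq2^{k_j-k}$ of them, equally spaced. Hence
\begin{equation}
\label{count}
\sum_{j(\omega)=j}\frac1{D(\omega)}=k_j+1,\qfor j\geq1,
\end{equation}
and the set of limit points of $\cT$ is
$$
\cC=\Big\{\zeta:\re\zeta\in\bigcup_{k\geq0}\Phi^k(C)\Big\}.
$$
By (\ref{vlip}), $H$ extends to a bi-Lipschitz map on $\overline\cT=\cT\cup\cC$ which moves no point by more than $10^{-3}$. \\

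\emph{Step 4: a decomposition of the Julia set.} For $\omega\in\cT$, put $\psi_\omega=G^\omega\circ\chi_{j(\omega)}$ and $r_\omega=2\rho_{j(\omega)}/D(\omega)$. Then $\psi_\omega$ is $r_\omega$-Lipschitz, and its image lies within distance $r_\omega$ of $H(\omega)$. By (\ref{klarge}) and (\ref{count}),
\begin{equation}
\label{small}
\sum_{\omega\in\cT}W_{j(\omega)}r_\omega\leq\frac12.
\end{equation}
We claim that
\begin{equation}
\label{decomp}
J(f)=H(\cC)\cup\bigcup_{\omega\in\cT}\psi_\omega(J_{j(\omega)}).
\end{equation}

The sets $\psi_\omega(J_{j(\omega)})$ are compact and lie in $J(f)$. They are non-empty when $j(\omega)$ is large, and $r_\omega\to0$ as $j(\omega)\to\infty$. Only finitely many $\omega$ have a given value of $j(\omega)$. Hence $H(\cC)\subset J(f)$, and the right-hand side of (\ref{decomp}) is a closed subset of $J(f)$. It remains to show that it contains every periodic point in $J(f)$.

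If $z\in J(f)$ lies in no petal, then $|f(z)|>|z|$, by Step 2. So every periodic orbit in $J(f)$ meets a petal. By (\ref{petal}) and induction, it suffices to prove the following: if $\zeta\in J(f)$ lies in no petal and $F(\zeta)=\psi_{\omega'}(b)$ with $b\in J_{j(\omega')}$, then $\zeta=\psi_\omega(b)$ for some $\omega$ with $j(\omega)=j(\omega')$. By Step 2, we have $\dist(\re\zeta,S')\leq0.6$. Choose lifts with $|A(\zeta)-\omega'|<1$, and put
$$
\omega=\zeta+\frac{\omega'-A(\zeta)}{p(\zeta)}.
$$
Then $|\omega-\zeta|<\frac12$ and $A(\omega)=\omega'$. So $\re\omega\in\Phi^{-1}(S)=S'$, and $\omega\in\cT$. Since $F$ is univalent on $B(\omega,2)$, we have $\zeta=G_\omega(F(\zeta))=\psi_\omega(b)$. This proves (\ref{decomp}).

Part (a) follows, with $\Lambda=H(\{\zeta:\re\zeta\in C\})$ as the bi-Lipschitz image. The annulus $\{203<\log|z|<698\}$ misses $Y$ and surrounds $\Lambda$, so it lies in a multiply connected Fatou component.

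For (b), note that $H(\cC)$ is a countable union of Lipschitz images of $C\times S^1$. Apply (\ref{decomp}) repeatedly, restricting each composition to the set where it is defined. A point of $J(f)$ either lies in the image of $H(\cC)$ under a finite, possibly empty, composition of maps $\psi_\omega$, or lies in the image of a composition of length $m$ for every $m$. The image of such a composition has diameter at most twice the product of the corresponding numbers $r_\omega$. By (\ref{small}), these diameters have sum at most $2^{1-m}$. So the points of the second kind form a set of zero length. This proves (b). \\

\emph{Step 5: covering numbers.} The argument here is similar to one used for inhomogeneous self-similar sets; compare \cite{Fraser}. Put $\nu(\eps)=N(C^*,\eps)/\eps$, and note that
\begin{equation}
\label{nu}
\nu(\eps/r)\leq r\nu(\eps),\qfor0<r\leq1.
\end{equation}
Let $\cT_j=\{\omega\in\overline\cT:\re\omega\leq\Phi(\alpha_j)\}$. By (\ref{decomp}), the set $J_j$ is covered by $H(\cT_j)$ and the sets $\psi_\omega(J_{j(\omega)})$ with $\omega\in\cT\cap\cT_j$.

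The real parts of points of $\cT_j$ lie in $\{\alpha_1,\alpha_2\}\cup\bigcup_k\Phi^k(C^*)$, where $k=0$ if $j\leq2$, and $0\leq k\leq k_j+1$ if $j\geq3$. For these $k$, the map $\Phi^k$ is $j^k$-Lipschitz on $I$. So the real parts are covered by $W_jN(C^*,\eps)$ intervals of length $\eps$. Since $H$ is $2$-Lipschitz, there is an absolute constant $K_0$ such that, for $0<\eps\leq1$, the closed $\eps$-neighbourhood of $H(\cT_j)$ is covered by $K_0W_j\nu(\eps)$ sets of diameter at most $\eps$. We claim that
\begin{equation}
\label{cover}
N(J_j,\eps)\leq2K_0W_j\nu(\eps),\qfor j\geq1\text{ and }0<\eps\leq1.
\end{equation}

We prove this for $\eps>2^{-m}$, and all $j$, by induction on $m$. The sets $\psi_\omega(J_{j(\omega)})$ with $\omega\in\cT\cap\cT_j$ and $r_\omega\leq\eps$ lie in the neighbourhood just described. Since $r_\omega\leq\frac12$, there are no other sets to consider when $m=1$. In general, if $r_\omega>\eps$, then $2\eps\leq\eps/r_\omega<1$. The inductive hypothesis and (\ref{nu}) then give
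$$
N(\psi_\omega(J_{j(\omega)}),\eps)\leq N(J_{j(\omega)},\eps/r_\omega)\leq2K_0W_{j(\omega)}r_\omega\nu(\eps).
$$
By (\ref{small}), the sum of these terms is at most $K_0\nu(\eps)$. This proves (\ref{cover}).

Since $\dist(u_j,C)\leq2^{-j}$, we have $N(C^*,\eps)\leq3N(C,\eps)+\log_2(1/\eps)$. Each bounded subset of $J(f)$ lies in some $J_j$, so the upper bound in (c) follows from (\ref{cover}).

For the lower bound, take a Euclidean disc $B\subset V$ that meets $J(f)$. As $f$ has order zero, there is $n$ with $\Lambda\subset f^n(B)$, and hence $\Lambda\subset f^n(J(f)\cap B)$. The map $f^n$ is Lipschitz on $B$ in the Euclidean metric. So $N(J(f)\cap V,\eps)$ is at least a constant multiple of $N(\Lambda,\eps)$, which by (a) is comparable to $N(C,\eps)/\eps$. This completes the proof.
\end{proof}

We finish by deducing Theorem~\ref{theo:dims}.
\begin{proof}[Proof of Theorem~\ref{theo:dims}]
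The inequalities are necessary. Indeed, $s_1\geq1$ by Theorem~A. Also, $J(f)$ is a countable union of sets $J(f)\cap V$, and each of these satisfies $\dim_H\leq\ldim\leq\udim\leq2$.

Conversely, suppose that $1\leq s_1\leq s_2\leq s_3\leq2$. By Lemma~\ref{lemm:sets}, there is a non-empty compact nowhere dense set $C\subset\R$ with
$$
\dim_HC=s_1-1,\qquad\ldim C=s_2-1,\qquad\udim C=s_3-1.
$$
Let $f$ be the function given by Theorem~\ref{theo:section}. Parts (a) and (b) of that theorem, with Lemma~\ref{lemm:falconer}(a), give $\dim_HJ(f)=s_1$. Part (c) gives $\ldim(J(f)\cap V)=s_2$ and $\udim(J(f)\cap V)=s_3$, for every bounded open set $V$ that meets $J(f)$. Finally, $\dim_PJ(f)=s_3$ by Lemma~\ref{lemm:falconer}(b).
\end{proof}

\end{document}
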